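# Zeros of abelian $L$-series in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Goss conjectured that, at each $p$-adic exponent, the zeros of a characteristic $p$ $L$-series generate a field of finite separable degree over $K_\infty$. We prove this for all Dirichlet $L$-series of all curves over $\mathbb F_p$, $p\ge5$, with a rational point at infinity, at every exponent and without any ordinarity assumption. The result also holds for Pellarin's $L$-series. It follows from an absolute bound: at most four zeros share a given large absolute value.

## 1. Introduction, results

Let $p$ be a prime. Let $K$ be the function field of a smooth, projective, geometrically connected curve over $\mathbb F_p$ with a rational point $\infty$, and let $A$ be the ring of functions regular away from $\infty$. We write $K_\infty=\mathbb F_p((\pi))$ for the completion, and $v$ for the valuation of $K_\infty^{\rm alg}$ with $v(\pi)=1$. For a non-zero ideal $I$, choose $h>0$ and $a\in A$ such that $I^h=(a)$ and $\pi^{\deg a}a$ is a $1$-unit. The unique $1$-unit whose $h$-th power is $\pi^{\deg a}a$ is denoted by $\langle I\rangle$.

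To a primitive Dirichlet character $\chi$ of $K$ with values in $\mathbb F_p^{\rm alg}$ and to $y\in\mathbb Z_p$, Goss [Go1] attaches the entire function
$$L(x)=\sum_{I}\chi(I)\langle I\rangle^y x^{\deg I}.\tag{1}$$
In his coordinates this is the value at $(x^{-1},-y)$. For $\chi=1$ it is the zeta function of $A$.

If $A=\mathbb F_p[\theta]$, $\pi=1/\theta$ and $t_1,\dots,t_s\in K_\infty^{\rm alg}$, we also consider
$$L(x)=\sum_{a\text{ monic}}a(t_1)\cdots a(t_s)\langle a\rangle^y x^{\deg a}.\tag{2}$$
For $s=1$, $y=-1$ and $x=\pi$, this is the value $L(\chi_t,1)$ computed by Pellarin [Pe1]. See [Go3, AP] for other exponents and several variables.

In both cases the coefficients lie in a finite extension $E$ of $K_\infty$. Our main result is the following.

**Theorem 1.** *Let $p\ge5$ and $y\in\mathbb Z_p$, and let $L$ be as in (1) or (2). The zeros of $L$ generate a finite extension of $K_\infty$. All but finitely many of them lie in the compositum of the extensions of $E$ of degree at most $4$.*

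For the series (1), this proves Goss's first form of the generalised Riemann hypothesis [Go2, Conjecture 4] at the place $\infty$.

Up to finitely many Euler factors, the zeta function of an abelian extension of $K$ is a product of series (1). Hence:

**Corollary 2.** *Let $p\ge5$. At every exponent $y$, the zeros of the Goss zeta function of the integral closure of $A$ in a finite abelian extension of $K$ generate a finite extension of $K_\infty$.*

Wan [Wa] showed that the zeros of the zeta function of $\mathbb F_p[\theta]$ are simple and lie in $K_\infty$. Diaz-Vargas [DV] gave another proof, and Sheats [Sh] treated $\mathbb F_q[\theta]$. Böckle [Bö] and Qiu [Qi] studied rings of class number one. The strongest earlier result is due to Kramer-Miller and Upton [KU], who determined the Newton polygon of the zeta function of every *ordinary* curve, over any finite field. For the zeros of Pellarin's series in the variable $t$, which is a different question, see [LH] and [Pe2, §8].

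Theorem 1 follows from a statement valid in every characteristic.

**Theorem 3.** *Put $\kappa_p=4$ for $p\ge5$, $\kappa_3=5$ and $\kappa_2=6$. Let $L$ be as in (1) or (2). Every sufficiently large circle $|x|=R$ contains at most $\kappa_p$ zeros of $L$, counted with multiplicity.*

It is essential that $\kappa_p$ does not depend on the genus or the conductor. Indeed $E$ has infinitely many extensions of degree $p$, but only finitely many of smaller degree.

*What is not proved.* We do not treat non-prime constant fields or places $\infty$ of higher degree, and Theorem 1 is left open for $p=2,3$. We do not prove Goss's stronger Conjecture 5 of [Go2], which predicts at most one zero on each large circle. The radius beyond which Theorem 3 applies is not effective.

*The size of the coefficients.* In (2), we may replace $p$ equal parameters $t$ by the single parameter $t^p$. After rescaling $x$, we may also absorb a parameter $\theta^{p^i}$, $i\ge0$, into $y$. We assume from now on that neither operation applies.

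If $y\in\mathbb Z_{\ge0}$, then $L$ is a polynomial. Otherwise, write $y=\sum y_tp^t$ in base $p$ and list the powers $p^t$, each repeated $y_t$ times. Let $\sigma(m)$ be the sum of the $m$ smallest terms of this list, with $\sigma(m)=0$ for $m\le0$, and put
$$G_h(n)=\sum_{l\le n}\sigma((p-1)l+h).$$

**Theorem 4.** *Let $y\notin\mathbb Z_{\ge0}$ and write $L=\sum L_nx^n$. There are $h\in\mathbb Z$ and $\mu,C\in\mathbb R$ such that, for all large $n$,*
$$G_h(n)-C\le v(L_n)-\mu n\le G_h(n+3)+C.$$

*The method.* As in [KU], we start from Anderson's trace formula and from the fact that the character $\langle\cdot\rangle^y$ has the same ramification at $\infty$ on every curve. Without ordinarity, the leading terms of the Fredholm determinant may cancel. We therefore study a formal left eigenvector of the operator. Its Taylor coefficients in the eigenvalue form what we call a *chain*.

A term of a chain has an *order*, which measures its growth. For one special sequence of orders no cancellation can occur. We reach that sequence from an arbitrary chain by applying bounded $\mathbb F_p((\pi^{p^t}))$-linear maps to the coefficients. Such maps cannot increase absolute values, so they give lower bounds for the original chain. They are variants of the Cartier operators used by Christol [Ch] and Derksen [De]. The asymptotic analysis is in the spirit of the theorems of Poincaré and Perron on linear recurrences.

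## 2. Chains of formal series

In this section $y\notin\mathbb Z_{\ge0}$. We write $\lg=-v$. The coefficient of $z^n$ in a series $X$ is $X(n)$, and $\lg X$ is the sequence $(\lg X(n))_n$. For sequences, $F\prec F'$ means that $F-F'\to-\infty$ at $+\infty$, and $F\lesssim F'$ means that $F-F'$ is bounded above there.

Fix a non-decreasing sequence $(\nu_s)_{s\in\mathbb Z}$, zero for $s\ll0$, whose non-zero terms are the $p^t$, each repeated $y_t$ times. Then $\nu_{s+p-1}\ge p\nu_s$. Put
$$w(m)=\sum_{s\le m}\nu_s,\qquad W(m)=w(m)-w(m-p),$$
$$T(m)=\sum_{j\ge0}\nu_{m-j(p-1)},\qquad M(m)=\sum_{j=0}^{p-1}T(m-j),$$
$$G(n)=\sum_{l\le n}w((p-1)l),\qquad \Gamma(n)=\sum_{l\le n}w((p-1)l+1).$$
We have $w(m+p-1)\ge pw(m)$, and likewise for $T$. If $\nu_m>0$, then $W(m)\le w(m)<p\nu_m$. From these facts and the definitions we get
$$w(m)\le\nu_{m+p}-\nu_{m+1},\qquad M(m)\le T(m+p-1),\tag{3}$$
$$M(m)=w(m)+T(m-p+1),\qquad M(m+1)=w(m)+T(m+1),\tag{4}$$
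$$M(m+p-1)-M(m)=W(m+p-1),\qquad M((p-1)n+1)=\Gamma(n)-G(n-1).\tag{5}$$

Consider a product
$$B=P(z)\prod_{t\ge t_0}(1-\pi^{p^t}/z)^{y_t}=\sum_m e_mz^{-m},\qquad 0\ne P\in E[z,z^{-1}].\tag{6}$$
All coefficients of $(1-1/z)^{y_t}$ are non-zero. Hence $(m,v(e_m))$ lies on the Newton polygon of $B$ for all large $m$. After shifting the indices of $(\nu_s)$ and multiplying $B$ by a constant, we therefore have $v(e_m)=w(m)$ for large $m$. A product (6) with this property is called a *multiplier*.

### 2.1 Orders

**Definition 5.** A series $X\in E((z))$ has *order at most $k$* if
$$\lg X(n)\prec M((p-1)n+k+1).$$
Its *order* is the infimum of these integers $k$, possibly $-\infty$. It is *pure of order $k$* if $\lg X(n)-M((p-1)n+k)$ is finite and constant for large $n$.

Let $B$ be a multiplier. If $X$ has order at most $k$, we put $\Phi X=B(z)X(z^p)$. The coefficients $\sum_nX(n)e_{pn-l}$ of this two-sided series converge, and they decay faster than any exponential as $l\to-\infty$.

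Given $k$, we use the following notation, adding a subscript $k$ to $a$ and $b$ when needed:
$$m_i=(p-1)i+pk,\qquad \xi_i=X(i+k)e_{m_i},\qquad \alpha_i=\nu_{m_i},\qquad \beta_i=\nu_{m_i+p},$$
$$a(i)=T(m_i-p+1),\qquad b(i)=T(m_i+1),$$
$$g(i,l)=\min\{a(i)-a(l),\ b(i)-b(l)\}.$$
The increments $a(i+1)-a(i)$ and $b(i+1)-b(i)$ are $\alpha_i$ and $\beta_i$, and $a_{k+1}=b_k$. The minimum defining $g$ is its first term if $l\le i$, and its second term if $l\ge i$. By (4), $X$ has order at most $k$ exactly when $\lg\xi\prec b$, and order at most $k-1$ exactly when $\lg\xi\prec a$.

**Lemma 6.** *Fix $k$. For every large $i_1$ there is a matrix $(H(i,l))_{i,l\ge i_1}$ with $\lg H(i,l)=g(i,l)$, such that the following statements hold for $X$ of order at most $k$.*

1. *We have $\lg\Phi X\prec b$ and, for $i\ge i_1$,*
$$\xi_i=\sum_{l\ge i_1}H(i,l)\Big((\Phi X)(l)-\sum_{n<i_1+k}X(n)e_{pn-l}\Big).$$
2. *Every sequence $\eta$ with $\lg\eta\prec b$ agrees for $l\ge i_1$ with $\Phi X$, for some such $X$.*
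3. *If the increments of a sequence $Z$ lie in $[\alpha_i,\beta_i]$ for large $i$, and $\lg\Phi X\lesssim Z$, then $\lg\xi\lesssim Z$.*
4. *If $\lg\Phi X\prec a$, then $X$ is pure of order $k$ or has order less than $k$. Among such $X$, the second case is defined by the vanishing of one linear form.*

*Proof.* The term $\xi_i$ contributes $N(l,i)\xi_i$ to $(\Phi X)(l)$, where $N(l,i)=e_{m_i+i-l}/e_{m_i}$. By convexity of $w$,
$$w(m_i)-w(m_i+i-l)\le\begin{cases}(l-i)\alpha_i&\text{if }l\ge i,\\ (l-i)\beta_{i-1}&\text{if }l\le i,\end{cases}\tag{7}$$
with equality for $|l-i|=1$. So, for large indices, $N(i,i)=1$ and $\lg N(l,i)=g(l,i)$ when $|l-i|=1$. Since $\alpha$ and $\beta$ at least double at each step,
$$\lg N(l,i)\le g(l,i)-\tfrac12\alpha_{\max(i,l)-1}+O(1)\qquad(|l-i|\ge2).\tag{8}$$

On the indices $\ge i_1$, the operator $1-N$ has norm less than $1$ for the weight $(a+b)/2$. Put $H=\sum_{n\ge0}(1-N)^n$. Each entry $H(i,l)$ is a sum over paths from $l$ to $i$. The monotone path with steps of length one contributes exactly $g(i,l)$.

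Every other path contributes less. Indeed $g(i,i')+g(i',l)\le g(i,l)$, a longer step loses by (8), and crossing an edge $\{s,s+1\}$ in both directions loses $\beta_s-\alpha_s$. Thus $\lg H=g$.

Both $N$ and $H$ preserve the condition $\lg(\cdot)\prec b$. On such sequences the double sums for $HN$ and $NH$ converge. This gives parts 1 and 2.

Part 3 follows from $Z(l)+g(i,l)\le Z(i)$ and $a\lesssim Z$.

In part 4 we have $\lg\xi\lesssim a$ by part 3. By (8), and since $\beta_i-\alpha_i\to\infty$, the equation of index $i$ gives
$$\lg\big(\xi_i+N(i,i-1)\xi_{i-1}\big)\prec a(i).$$
Hence $\xi_i/\prod_{i_1<l\le i}(-N(l,l-1))$ converges. Its limit is the required linear form. ∎

**Definition 7.** A *chain* consists of a multiplier and a sequence $(X_j)_{j\ge0}$ in $E((z))$ with poles of bounded order, such that, with $X_{-1}=0$ and some constant $C$,
$$\lg X_j(n)\le\Gamma(n)+C,\qquad \lg(\Phi X_j-X_{j-1})(l)\le C(l+1)$$
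for all $j$, all $n$ and all $l\ge0$. A chain $(X'_j)$, possibly with another multiplier, is *dominated* by $(X_j)$ if for some $C$ and all $j,n$,
$$\lg X'_j(n)\le\max_{n'\le n}\big(\lg X_j(n')+C(n-n'+1)\big).$$

Domination is transitive and does not increase orders. Write $k_j$ for the order of $X_j$. Then
$$k_j\le1,\qquad k_{j-1}\le pk_j.\tag{9}$$
For the first inequality, take $k=1$. Then $\lg\xi_i\lesssim\Gamma(i)$, and the increments of $\Gamma$ are $w(m_i)\le\beta_i-\nu_{m_i+1}$. The second inequality follows from Lemma 6(1) and $T\le M$.

By (3), for every integer $k$,
$$pk-k_{j-1}\ge2p-1\ \Longrightarrow\ \lg X_{j-1}\prec a_k.\tag{10}$$
In particular, **$X_j$ is pure if $k_j$ is finite and $pk_j-k_{j-1}\ge2p-1$.**

Finally, if $X=X_j$ has order at most $k$, Lemma 6(1) gives, for $i\ge i_1$,
$$\xi_i=\sum_{l\ge i_1}H(i,l)X_{j-1}(l)+\varepsilon_i,\qquad \lg\varepsilon_i\le a(i)+\Gamma(i_1+k-1)+C',\tag{11}$$
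where $C'$ depends on neither $j$ nor $i_1$.

### 2.2 Lowering the order

Let $X$ have order at most $k$, and suppose that $f=\Phi X$ converges on the punctured disc $v(z)>r_0$. Suppose also that the zeros of $B$ in this disc are the points $\pi^{p^t}$, with multiplicities $y_t$. Put
$$\psi=f/B,\qquad \omega=z\,d\psi/dz.$$
Assume $\omega\ne0$. For $r>r_0$ outside a discrete set, $\omega$ has a single dominant term on the circle $v(z)=r$. Let $d$ be its exponent; it is prime to $p$. If $\nu_s<r<\nu_{s+1}$, define the *level*
$$\ell(r)=s-d+\lceil d/p\rceil .$$

**Lemma 8.**

1. *If $\omega\ne0$, then $\ell$ is non-decreasing and $\ell\le k$.*
2. *If $X$ is pure of order $k$, then $\omega\ne0$ and $\ell(r)=k$ for large $r$.*
3. *If $X$ has order $-\infty$, then $\omega=0$ and $\psi=X(z^p)$.*

*Proof.* We first show that $\ell$ is non-decreasing. The function $d-\lceil d/p\rceil$ is non-decreasing in $d$. As $r$ increases, $d$ falls at the zeros of $\omega$ and rises at its poles. At $r=p^t$, the index $s$ rises by $y_t$, and $d$ rises by at most $y_t+1$.

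Suppose $d$ rises by exactly $y_t+1$. In a normalised coordinate, the reduction of $\omega$ on that circle is proportional to $z^d(1-1/z)^{-y_t-1}$, where $d$ is the exponent before the jump. Its expansion at infinity contains $z^{d-i}$ for $0\le i\le p-1-y_t$. None of these exponents is divisible by $p$, so one of $d+1,\dots,d+y_t$ is. Thus $d-\lceil d/p\rceil$ rises by at most $y_t$ in every case, as required.

Next, let $i$ be large and $\alpha_{i-1}\le r\le\alpha_i$. Let $X^{<}$ be the part of $X$ of degree less than $i+k$, and put
$$D=f-BX^{<}(z^p)=\Phi(X-X^{<}).$$
By Lemma 6(3), $\lg\xi\lesssim a$. We estimate $D(l)z^l$ on $v(z)=r$, using the second expression for $l\le i$ and the first for $l>i$. By (7), the contribution of $X(i'+k)$ has logarithmic size at most $a(i)-ir+O(1)$, minus
$$(i'-i)(\beta_{i'-1}-\alpha_{i'-1})+(i-l)(\beta_{i'-1}-r)\quad\text{if }l\le i\le i',$$
$$(l-i)(r-\alpha_{i'})\quad\text{if }i'<i<l.$$
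These quantities are non-negative. The terms $f(l)z^l$ with $l>i$ contribute at most $O(i)-ir$. So $D$ has logarithmic norm at most $a(i)-ir+O(1)$.

Now $D/B=\psi-X^{<}(z^p)$ and $\omega=z\,d(D/B)/dz$. Up to a constant, the logarithmic norms of both are therefore bounded by a continuous function of $r$ with slope $-(i+s)$, where $\nu_s<r<\nu_{s+1}$. Moreover
$$i+s=p(i+k)-(m_i-s),\qquad 1\le m_i-s\le p-1.$$
So the exponent $i+s$ is prime to $p$ and corresponds to level $k$. If $\ell$ ever exceeded $k$, we would have $d\le i+s-1$ for all large $r$, contradicting the bound. This proves part 1.

If $X$ is pure of order $k$, take $r=(\nu_s+\nu_{s+1})/2$ large. The term $l=i'=i$ then strictly dominates $D$. Hence $z^{i+s}$ dominates $D/B$ and $\omega$. This proves part 2.

If $X$ has order $-\infty$, part 1 forces $\omega=0$. The poles of $\psi$ have order less than $p$, so there are none. The bound on $\psi-X^{<}(z^p)$ decays faster than any power of $|z|$. Comparing Laurent coefficients gives $\psi=X(z^p)$. ∎

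**Proposition 9.** *Suppose $y\notin\mathbb Z$. Let $(X_j)$ be a chain, and fix $j$ such that $k=k_j$ is finite and*
$$p(k-p+1)-k_{j-1}\ge2p-1.$$
*Then some chain dominated by $(X_j)$ has $j$-th order in $[k-p+1,\,k-1]$.*

*Proof.* By (10), $\lg X_{j-1}\prec b_{k-p}$. By Lemma 6(2), we can write $X_j=X+X^*$, where $X^*$ has order at most $k-p$ and $\Phi X$ converges near $0$. Then $X$ is pure of order $k$. Let $\omega$ be attached to $X$.

Since $y\notin\mathbb Z$, there are arbitrarily large $t$ of one of the following types.

- (i) $0<y_t<p-1$. Put $Q=p^{t+1}$.
- (ii) $y_t=p-1$ and $y_{t+1}=0$. Put $Q=p^{t+2}$.

Choose such a $t$, so large that $\ell=k$ on both sides of $\nu=p^t$. Put $E_Q=\mathbb F_p((\pi^Q))$.

Across $r=\nu$, the quantity $d-\lceil d/p\rceil$ rises by exactly $y_t$. So $d$ rises by $y_t$ or $y_t+1$, and by exactly $p$ in case (ii). In the coordinate $Z=z/\pi^\nu$, the reduction of $\omega$ is thus proportional to
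$$Z^d\,\frac{1-\epsilon Z}{(1-Z)^{y_t+1}},$$
where $d$ is the exponent after the jump, and $\epsilon=0$ in case (ii).

The expansion of this function at $0$ contains a term $Z^{d+\kappa}$, with $1\le\kappa\le p-1$ in case (i) and $\kappa=p$ in case (ii). In case (i) this holds because $2\le y_t+1\le p-1$, so that $1-\epsilon Z\not\equiv(1-Z)^{y_t+1}\pmod{Z^p}$. In both cases $Q\nmid\kappa\nu$.

We now remove the first zeros of $B$. Let $u=\prod(1-z/\zeta)$, taken over the zeros $\zeta\neq0$ of $B$ with $v(\zeta)\le\nu$. Then $\widetilde B=B/u$ is a multiplier, and $\widetilde B/c$ has coefficients in $E_Q$ for some $c\in E^\times$. Put
$$\gamma(z)=\prod_{i\ge0}u(z^{p^i})^{-1}.$$
Then $\lg\gamma(n)\le n\nu$ and $\gamma(z^p)=u(z)\gamma(z)$. Hence $\widetilde\Phi(\gamma Y)=\gamma\,\Phi Y$ for every $Y$ of order at most $1$, and $(\gamma X_{j'})_{j'}$ is a chain for $\widetilde B$.

The function attached to $\gamma X$ is $\widetilde\omega=\gamma(z^p)\omega$. It has the same reduction as $\omega$ on $v(z)=\nu$. Write $\widetilde\omega=\sum_l q_lz^{d+l}$ on the annulus $\nu<v(z)<Q$. Then
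$$\lg q_l\le\lg q_0+l\nu,\quad\text{with equality for }l=0,\kappa.\tag{12}$$
Since $v(q_\kappa/q_0)\notin v(E_Q^\times)$, the elements $q_0,q_\kappa$ are orthogonal over $E_Q$. So there are $E_Q$-linear maps $P_0,P_\kappa:E\to E$ of norm at most $1$ such that $P_0$ fixes $q_0$ and kills $q_\kappa$, while $P_\kappa$ does the reverse.

Let these maps act on coefficients. They commute with multiplication by $\widetilde B/c$ and, on the annulus, by its inverse. By Lemma 6(4), there is a combination
$$P=c_0P_0+c_\kappa P_\kappa,\qquad c_0,c_\kappa\in E,\quad \max(|c_0|,|c_\kappa|)=1,$$
such that $P(\gamma X)$ has order less than $k$.

The function attached to $P(\gamma X)$ is $P(\widetilde\omega)$. Its coefficients satisfy the bound in (12), with equality for $l=0$ or for $l=\kappa$. For $r$ slightly larger than $\nu$, its dominant exponent is therefore at most $d+p$, and its level is at least $k-p+1$. By Lemma 8(1), $P(\gamma X)$ has order at least $k-p+1$. Adding $P(\gamma X^*)$ does not change this order.

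The required chain is $X'_{j'}=c^{j-j'}P(c^{j'-j}\gamma X_{j'})$, with multiplier $\widetilde B$. ∎

### 2.3 Regular series

**Definition 10.** Let $X$ have finite order $k$. Put $m=(p-1)n+k$ and $\rho(n)=\lg X(n+1)-\lg X(n)$.

- $X$ is *regular* if $\rho(n)$ is an integer in $[W(m+p-1),W(m+p)]$ for all large $n$.
- The index $n$ is *saturated* if $\rho(n)=W(m+p)$.
- The index $n$ is *marked* if $\lg X(n')-\lg X(n)\notin p\nu_m\mathbb Z$ for all $n'>n$.
- A regular $X$ is *strictly regular* if all large indices are marked.

A pure series is strictly regular. Indeed, by (5), $\lg X(n')-\lg X(n)$ is a sum of terms $\nu_s$ with $s\ge m$. Between $1$ and $p-1$ of them equal $\nu_m$, and the others are divisible by $p\nu_m$.

**Lemma 11.** *In a chain, suppose that $X_{j-1}$ is regular, with increments $\rho$. Use the notation attached to $X_j$ and $k=k_j$, and put $c=pk-k_{j-1}\ge0$. Suppose that each large $n$ satisfies one of the following conditions:*

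- *(a) $n$ is marked for $X_{j-1}$;*
- *(b) $\rho(n)>\beta_n$;*
- *(c) $c\ge p-1$ and $\rho(n)>\alpha_n$.*

*Then:*

1. *$X_j$ is regular, and $\lg\xi_i\ge\lg X_{j-1}(i)$ for large $i$.*
2. *If (a) or (b) holds for all large $n$, every large index is marked or saturated for $X_j$.*
3. *If (a) holds and $\rho(n)<\beta_n$ for all large $n$, then $X_j$ is strictly regular, and the increments of $\lg\xi$ are eventually at most $\max(\alpha_i,\rho(i))$.*

*Proof.* Write $\eta=\lg X_{j-1}$. For an index $n$ put $m=(p-1)n+k_{j-1}$, so that $\alpha_n=\nu_{m+c}$ and $\beta_n=\nu_{m+c+p}$. If $c\ge p-1$, then $\rho(n)\le W(m+p)<\beta_n$.

We first show that, for large $n$,
$$\nu_{m+c+1}>\nu_m.\tag{13}$$
If equality holds, then $c\le p-3$, and
$$b(n)=\nu_m+T(m+c+2-p)\le M(m)\le\eta(n)+O(1).$$
Since $\eta\prec b$, this happens only finitely often.

*Suppose that $\eta-a$ is bounded above.* Its values lie eventually in one coset of $\mathbb Z$. If its upper limit were finite, it would be attained at two large indices $n<n'$, and never exceeded after $n$. Then $\rho(n)\le\alpha_n$. So $n$ is marked and $\alpha_n>\nu_m$. But then $\eta(n')-\eta(n)=\sum_{n\le s<n'}\alpha_s$ is divisible by $p\nu_m$, a contradiction. Hence $\eta\prec a$. So $X_j$ is pure, and all the assertions hold.

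*Suppose that $\eta-a$ is unbounded above.* Fix a large $i_1$ and put
$$F(i)=\max_{l\ge i_1}\big(\eta(l)+g(i,l)\big).$$
We claim that the maximum is attained at a single index $l(i)$.

Let $n<n'$ both attain it. Comparing $n$ with $n+1$ gives $\rho(n)\le\alpha_n$ if $n<i$, and $\rho(n)\le\beta_n$ in all cases. So (b) fails at $n$. If (c) holds at $n$, then $n\ge i$, and $\rho<\beta$ excludes the equality at $n'$. Thus $n$ is marked. But
$$\eta(n')-\eta(n)=g(i,n)-g(i,n')$$
is a sum of terms $\alpha_s$ or $\beta_s$, one for each $n\le s<n'$. The first is at least $\rho(n)>\nu_m$, and the others are at least $\nu_{m+p-1}$. All are divisible by $p\nu_m$. This contradiction proves the claim.

Since $F-a\to\infty$, formula (11) gives $\lg\xi_i=F(i)$ for large $i$. The increments of $F$ are integers in $[\alpha_i,\beta_i]$, and $\lg X_j(i+k)=F(i)+w(m_i)$. This proves part 1.

For part 2, if $l(i)>i$, then $F(i+1)=F(i)+\beta_i$, and $i+k$ is saturated. Suppose instead that $n=l(i)\le i$. Then $n$ is marked. Let $i'>i$ and $n'=l(i')$. We have $n'\ge n$, because $g(i',l)-g(i,l)$ is non-decreasing in $l$.

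If $n'=n$, then $F(i')-F(i)=a(i')-a(i)$, and the argument for pure series applies. If $n'>n$, then
$$\lg X_j(i'+k)-\lg X_j(i+k)=\eta(n')-\eta(n)+g(i',n')-g(i,n)+\big(w(m_{i'})-w(m_i)\big).$$
The two values of $g$ are divisible by $p\nu_m$, as above. So is the last bracket, by (13). The left side is therefore not divisible by $p\nu_m$, and so not by its multiple $p\nu_{m_i}$. Hence $i+k$ is marked.

In part 3 we always have $l(i)\le i$. So $F(i+1)=\max(F(i)+\alpha_i,\eta(i+1))$, and both assertions follow. ∎

*Remark.* Suppose that Lemma 6 applies at $i_1$, that the hypotheses of Lemma 11 and (13) hold for all $n\ge i_1$, and that
$$\lg X_{j-1}(i_1)>a(i_1)+\Gamma(i_1+k-1)+C'.\tag{14}$$
Then $F(i)>\lg\varepsilon_i$ for all $i\ge i_1$. So the conclusions hold for all $i\ge i_1$.

### 2.4 The growth of a chain

Let $(X_j)$ be a chain whose orders are not all $-\infty$. By (9), some order is non-negative. Let $J_0$ be the first index with $k_{J_0}\ge0$, and put $J=J_0+1$.

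**Proposition 12.** *There is a dominated chain $(X'_j)$ such that $X'_J$ is strictly regular of order $0$ or $1$.*

*Proof.* *Suppose that $y$ is a negative integer.* Then $\nu_{s+p-1}=p\nu_s$ for large $s$, so $\alpha_n$ and $\beta_n$ are eventually proportional to $p^n$. The first term of finite order is pure.

Assume that $X_{j-1}$ is strictly regular, with $\rho(n)$ eventually proportional to $p^n$. Since $\lg X_{j-1}\prec b$, we have $\rho<\beta$. So $X_j$ is strictly regular by Lemma 11. By the proof of that lemma, either $X_j$ is pure, or $\rho>\alpha$ and $\lg\xi_i=\lg X_{j-1}(i)$ for large $i$. In both cases its increments are again proportional to $p^n$. Thus $X'=X$ will do.

*Suppose now that $y\notin\mathbb Z$.* We compare the orders with the sequence $1-p^{J-j}$. For $-1\le j\le J$ put $\delta_j=k_j-(1-p^{J-j})$. Then
$$pk_j-k_{j-1}=p-1+p\delta_j-\delta_{j-1}.\tag{15}$$
We have $\delta_{J_0}\ge1$.

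If some $\delta_j$ exceeds $p$, take the least such $j$. By (15), Proposition 9 applies. It lowers $\delta_j$, leaves it at least $2$, and increases no other order. After finitely many such steps we obtain a dominated chain in which all $\delta_j\le p$ and some $\delta_j\ge1$. We keep the notation $X_j$ for this chain.

At the first index with $\delta_j\ge1$, the series $X_j$ is pure, by (10) and (15). Let $j$ be the *last* index at most $J$ such that $\delta_j\ge1$ and $X_j$ is pure. We show that $X_j,\dots,X_J$ are strictly regular. Say that a regular series has property $(\dagger)$ if $\rho(n)<\nu_{m+2p-2}$ for large $n$, in the notation of Definition 10. There are three steps.

*The step from $j$ to $j+1$.* By (9) and (15), $\delta_{j+1}\ge0$. If $\delta_{j+1}\ge2$, then $X_{j+1}$ is pure, contrary to the choice of $j$. So $\delta_{j+1}\in\{0,1\}$. By (13) at the index $n+1$,
$$\rho(n)=W(m+p-1)<p\nu_{m+p-1}\le\beta_n.$$
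Hence $X_{j+1}$ is strictly regular.

If $\delta_{j+1}=1$, then $c\ge p-1$. So $\rho(i)\le W(m_i)<\nu_{m_i+p-1}$, and $\alpha_i$ satisfies the same strict bound. By Lemma 11(3), the increments of $X_{j+1}$ are less than $p\nu_{m_i+p-1}$. So $X_{j+1}$ has $(\dagger)$.

*A later step from a strictly regular term with $\delta=1$ and $(\dagger)$.* The next value of $\delta$ is non-negative, by (9) and (15). If it were positive, then $c\ge2p-2$ and $\rho<\alpha$, so the next term would be pure. This is excluded. Thus the next value is $0$ and $c=p-2$. Now $(\dagger)$ says that $\rho<\beta$, so the next term is strictly regular.

*A later step from a strictly regular term with $\delta=0$.* The next value of $\delta$ is again non-negative, and a positive value would give a pure term. Thus it is $0$, $c=p-1$ and $\rho<\beta$. The next term is strictly regular.

So $X_J$ is strictly regular, of order $\delta_J\in\{0,1\}$. ∎

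**Proposition 13.** *If the orders of a chain are not all $-\infty$, there is $j$ such that*
$$\Gamma(n)-G(n-3)\lesssim\lg X_j(n)\lesssim\Gamma(n)-G(n-6).$$

*Proof.* Take $(X'_j)$ from Proposition 12. By (9), its orders from $J$ on are $0$ or $1$, and they stay at $1$ once they reach it.

All these terms are regular, by Lemma 11. In a step from order $0$ to order $0$, we have $c=0$ and saturated indices satisfy (b). So the property "marked or saturated" is preserved. From order $0$ to order $1$, we have $c=p$ and saturated indices satisfy (c). From order $1$ to order $1$, we have $c=p-1$ and all indices satisfy (c).

Put $Z_e(i)=a_0(i)+e\,w((p-1)i)$, so that $Z_1(i)=M((p-1)i)$. By Lemma 11(1),
$$Z_{e+1}\lesssim\lg X'_{J+e}\quad\text{as long as $X'_{J+e}$ has order }0.\tag{16}$$

*The order $1$ is reached.* Suppose not. We have $\Gamma(i-1)\le2w((p-1)i)$. By (16), condition (14) then holds for $X'_{J+2}$ at some large $i_1$. By the Remark, Lemma 11 applies from this same $i_1$ at every later step, and gives
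$$\lg X'_{j+1}(i_1)\ge\lg X'_j(i_1)+w((p-1)i_1)\qquad(j\ge J+2).$$
This contradicts $\lg X'_j(i_1)\le\Gamma(i_1)+C$.

So $(X'_j)$ reaches order $1$, and by domination so does $(X_j)$. Let $j_1\ge-1$ be the last index at which $X_{j_1}$ has order at most $0$.

*One of $X_{j_1+3}$ and $X'_{j_1+3}$ is regular of order $1$.* Put $r=j_1-J_0+1\ge0$, so that $j_1+3=J+r+1$. Suppose that $X'_{j_1+3}$ has order $0$. By (16) and Lemma 6(1), $Z_{r+1}\prec b_0$.

Let $1\le e\le r$ and $m=(p-1)i$, with $i$ large. Then
$$\nu_m\le Z_e(i+1)-Z_e(i)\le Z_r(i+1)\le T(m+p)-w(m+p-1)\le\nu_{m+p}.$$
So Lemma 6(3), with $k=0$, applies to $Z_e$. Since $X_{J_0-1}$ has negative order, $\lg X_{J_0-1}\lesssim Z_1$. After $r$ steps we get
$$\lg X_{j_1}\lesssim Z_{r+1}\prec b_0=a_1.$$
Hence $X_{j_1+1}$ is pure of order $1$, and the following terms are regular. This proves the assertion. Replacing $X'$ by $X$ if necessary, we assume that $X'_{j_1+3}$ is regular of order $1$.

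*Conclusion.* Put $Y_e(n)=\Gamma(n)-G(n-1-e)$ for $e\ge0$. By (5), $Y_0(n)=M((p-1)n+1)$. Hence
$$\lg X_{j_1}\lesssim Y_0\lesssim\lg X'_{j_1+3}.$$
For $k=1$, the increments of $Y_e$ are $w(m_i)-w((p-1)(i-e))$, which lie in $[\alpha_i,\beta_i]$. Also $Y_e(i)+w(m_i)=Y_{e+1}(i+1)$. With $j=j_1+5$, Lemmas 6(3) and 11(1) therefore give
$$\lg X_j\lesssim Y_5,\qquad Y_2\lesssim\lg X'_j.$$

By domination,
$$\lg X'_j(n)\lesssim\max\big(\lg X_j(n),\,\Gamma(n-1)\big).$$
Moreover
$$G(n-3)\le2p\,\nu_{(p-1)(n-3)}\le\tfrac12\nu_{(p-1)n},\tag{17}$$
so $\Gamma(n-1)\prec Y_2(n)$. Therefore $Y_2\lesssim\lg X_j$. ∎

## 3. Proof of the Theorems

We need two lemmas to attach a chain to $L$. Let $\mathcal O$ be the ring of integers of $E$. Let $\mathcal E$ be the ring of series $\sum_{i\in\mathbb Z}c_iz^{-i}$ with $c_i\in\mathcal O$ and $c_i\to0$ as $i\to+\infty$.

**Lemma 14.** *There exist*

- *a product $B\in\mathcal E$ of the form (6), whose zeros in $0<|z|<1$ have multiplicity less than $p$,*
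- *a set $S\subset\mathbb Z$, bounded below and containing all large integers,*
- *elements $\varphi_l=z^{-l}+\sum_{l'\notin S}c_{ll'}z^{-l'}$ of $\mathcal E$, for $l\in S$,*

*such that, after rescaling $x$, we have $L(x)=\det(1-x\Theta)$. Here $\Theta_{il}$, for $i,l\in S$, is the coefficient of $z^{-pi}$ in $B\varphi_l$.*

*Proof.* This is the local comparison of [KU], with a tame twist. We use two standard results. In both, tensor products with $\mathcal O$ are completed, and $\tau$ is semilinear for $\mathrm{Frob}\otimes1$.

*Katz's correspondence* ([Ka, §4.1], [KU, §3]). Let $R$ be $A$ or $\mathbb F_p((z))$. Continuous characters $\pi_1(\operatorname{Spec}R)\to\mathcal O^\times$ correspond to étale $\tau$-modules of rank one over $R\otimes\mathcal O$. The correspondence is compatible with base change and tensor products. We normalise it so that $\tau^{\deg\mathfrak p}$ acts on the fibre at $\mathfrak p$ by the value of the character at $\mathfrak p$.

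*Anderson's trace formula* ([An], [KU, §3]). Let $\mathcal M$ be a finite projective $\tau$-module over $A\otimes\mathcal O$. On $\mathcal W=\operatorname{Hom}(\mathcal M,\Omega_A^1\otimes\mathcal O)$, let $\Theta$ send $f$ to $\mathcal C\circ f\circ\tau$, where $\mathcal C$ is the Cartier operator. Then $\Theta$ is compact, and
$$\det(1-x\Theta)=\prod_{\mathfrak p}\det\big(1-x^{\deg\mathfrak p}\tau^{\deg\mathfrak p}\mid\mathcal M/\mathfrak p\big)^{-1},$$
where each local determinant is taken over $(A/\mathfrak p)\otimes\mathcal O$.

Put $B_y=\prod_{t\ge0}(1-\pi^{p^t}/z)^{y_t}$. Over $\mathbb F_p[1/z]$, consider the free module of rank one on which $\tau$ acts by $B_y$. Its character is $\langle\cdot\rangle^y$, as one sees by taking the product of $B_y$ over the roots of a prime polynomial.

For the series (2), take $B=c\,B_y\prod_i(t_i-1/z)$, with $c\ne0$ chosen so that $B$ is integral, and take the corresponding free module. The assertion on multiplicities follows from our normalisation of the $t_i$.

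For the series (1), let $\mathcal M$ be the tensor product of the module of $\langle\cdot\rangle^y$ with a module for $\chi$. For the latter, take the appropriate eigenspace in $A'\otimes\mathcal O$, where $A'$ is the integral closure of $A$ in the extension cut out by $\chi$. Its Euler factors at ramified primes are $1$.

Let $z$ be the local parameter on the curve corresponding to $\pi$. By class field theory, the local character at $\infty$ agrees with that of $B_y$ on the $1$-units. Their quotient is tame, so it is given by $\tau=cz^s$ with $c\in\mathcal O^\times$ and $s\in\mathbb Z$. Thus $\mathcal M\otimes\mathcal E$ has a basis on which $\tau$ acts by $B=cz^sB_y$.

In both cases, this basis and $dz/z$ embed $\mathcal W$ in $\mathcal E$. The operator becomes $f\mapsto U(Bf)$, where $U(\sum c_iz^{-i})=\sum c_{pi}z^{-i}$.

The reduction of $\mathcal W$ is the space of sections of a line bundle on the affine curve. Let $S$ be its set of pole orders at $\infty$. By Riemann–Roch, $S$ is bounded below and contains all large integers. Consider the map sending $f\in\mathcal W$ to its coefficients of $z^{-l}$, $l\in S$. It is an isomorphism onto the null sequences in $\mathcal O$, since it is an isomorphism after reduction. The $\varphi_l$ are the preimages of the standard basis. ∎

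Suppose now that $y\notin\mathbb Z_{\ge0}$. Rescaling $x$ once more and indexing $(\nu_s)$ suitably, we may assume that $B$ is a multiplier.

**Lemma 15.** *There are a chain $(X_j)$ whose orders are not all $-\infty$, an integer $n_1$, and elements $u_n\in E^\times$ with $v(u_n)=\Gamma(n)+O(1)$, such that*
$$v\big(L_{n-j+n_1}-u_nX_j(n)\big)\ge\nu_{(p-1)n}-O(1)\tag{18}$$
*for large $n$, uniformly in $j$.*

*Proof.* Choose $i_0$ larger than every integer outside $S$. Then
$$v(\Theta_{il})\ge w(pi-\max(l,i_0))-O(1),$$
and $v(\Theta_{l+1,l})=w((p-1)l+p)$ for large $l$. Choose $u_l\in E^\times$ with $u_{l+1}=u_l\Theta_{l+1,l}$ for large $l$. Then $v(u_l)=\Gamma(l)+O(1)$.

The conjugate matrix $\Theta'_{il}=u_i^{-1}\Theta_{il}u_l$ has $\Theta'_{l+1,l}=1$ for large $l$. We claim that
$$v(\Theta'_{il})\ge\nu_{(p-1)\max(l,i-1)}-O(1)\qquad(i\ne l+1).\tag{19}$$
Put $\Delta(i,l)=w(pi-l)+\Gamma(l)-\Gamma(i)$. Then $\Delta(i,i-1)=0$, and
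$$\Delta(i,l)-\Delta(i,l-1)=w((p-1)l+1)-\nu_{pi-l+1}.$$
For $l\ge i$ this difference is at least $\nu_{(p-1)l}$. For $l\le i-1$ it is at most $-\nu_{(p-1)(i-1)}$, by (3). This gives (19).

Let $S_N=S\cap(-\infty,N]$. Its cardinality is $N+n_1+1$ for large $N$, with $n_1$ fixed. Take the submatrix of $\lambda-\Theta'$ with rows in $S_{N+1}$ and columns in $S_N$. Its signed maximal minors form a left null vector $(P_n^{[N]}(\lambda))_{n\in S_{N+1}}$, with
$$P^{[N]}_{N+1}=\det(\lambda-\Theta|_{S_N}).$$

By (19), all but finitely many entries of $\Theta'$ are integral. So the coefficients of all these polynomials are uniformly bounded. The equation of column $l$ then shows that the coefficients of $P^{[N]}_{l+1}-\lambda P^{[N]}_l$ have valuation at least $\nu_{(p-1)l}-O(1)$. Consequently the coefficients of
$$\det(\lambda-\Theta|_{S_N})-\lambda^{N+1-n}P_n^{[N]}$$
have valuation at least $\nu_{(p-1)n}-O(1)$.

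Since $E$ is locally compact, along a subsequence of $N$ each $P_n^{[N]}$ converges coefficientwise to a series $\sum_jP_{n,j}\lambda^j$. Put
$$X_j=\sum_{n\in S}u_n^{-1}P_{n,j}z^n.$$
The coefficients of the finite determinants converge to those of $L$. This gives (18).

We also have $\lg X_j(n)\le\Gamma(n)+O(1)$ and $\sum_iX_j(i)\Theta_{il}=X_{j-1}(l)$ for $l\in S$. The last identity reads
$$(\Phi X_j-X_{j-1})(l)=-\sum_{l'\notin S}c_{ll'}(\Phi X_j)(l').$$
The coefficients $(\Phi X_j)(l')$ with $l'<i_0$ are uniformly bounded. Hence so are all the coefficients of $f_j=\Phi X_j-X_{j-1}$, and $(X_j)$ is a chain.

Suppose that all its orders are $-\infty$. We show by induction that $\lg X_j(n)\le C(j+1)$ for a fixed $C$. If the coefficients of $X_{j-1}$ are bounded, then $\psi=(X_{j-1}+f_j)/B$ is meromorphic on $0<|z|<1$. By Lemma 8(3), $\psi=X_j(z^p)$ near $0$, so $d\psi/dz=0$. Its poles have order less than $p$, so it has none. Letting $|z|\to1$ bounds its coefficients by a fixed multiple of the largest coefficient of $X_{j-1}+f_j$. This completes the induction.

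Now take $j=n+n_1$ in (18) and let $n\to\infty$. Since $\Gamma(n)/n\to\infty$, we obtain $L_0=0$. But $L_0=1$. ∎

*Proof of Theorem 4.* Apply Proposition 13 to the chain of Lemma 15. For some fixed $j$,
$$G(n-6)-O(1)\le v(u_nX_j(n))\le G(n-3)+O(1).$$
By (17) and (18), the same bounds hold for $v(L_{n-j+n_1})$ when $n$ is large. The function $w$ is a translate of $\sigma$, which gives $h$. The rescalings of $x$ give the term $\mu n$. ∎

*Proof of Theorem 3.* We may assume that $y\notin\mathbb Z_{\ge0}$. Put $V_n=v(L_n)-\mu n$. Suppose that the Newton polygon has a side joining the abscissae $n$ and $n+k$, with $n$ large and $k\ge4$. The point of abscissa $n+1$ lies on or above this side. Since $G_h(n+1)\ge pG_h(n)$, Theorem 4 gives
$$G_h(n+4)+C\ge V_{n+1}\ge\frac{k-1}{k}V_n+\frac1kV_{n+k}\ge\frac34G_h(n)+\frac{p^{k-4}}{k}G_h(n+4)-C.$$
As $G_h(n)\to\infty$, this forces $p^{k-4}<k$. That inequality means $k\le\kappa_p$. ∎

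*Proof of Theorem 1.* The conjugates over $E$ of a zero of $L$ are zeros of the same absolute value. More precisely, by Weierstrass preparation and Theorem 3, every sufficiently large zero is a root of a polynomial over $E$ of degree at most $4$.

Since $4<p$, such a zero generates a separable, tamely ramified extension of $E$. The local field $E$ has only finitely many tame extensions of degree at most $4$. The remaining zeros are finite in number and algebraic over $E$. ∎
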